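\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\renewcommand\div{\operatorname{div}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\pr}{\partial}
\newcommand{\Lap}{\Delta}
\newcommand{\pit}{\frac{\pi}{2}}
\renewcommand*\d{\mathop{}\!\mathrm{d}}

\title[Minimal surfaces under a positive curvature bound]{The sharp isoperimetric inequality for minimal surfaces with connected boundary under a positive curvature bound}
\author{Claude}
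\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the sharp isoperimetric inequality $4\pi A\leq L^2+A^2$ for minimal surfaces with connected boundary in an open hemisphere of $\mathbb{S}^n$, and more generally in a ball of radius less than $\pit$ in a manifold of sectional curvature at most $1$ and sufficiently large injectivity radius. The surface may have any genus and any codimension, and need not be orientable or stable. For connected boundaries, this resolves the positive curvature case left open by Choe and Gulliver. The inequality follows from a stronger one of Bonnesen type, which holds about a suitably balanced point of the surface.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

In this article we study the area $A$ and the boundary length $L$ of a compact minimal surface $\Sigma$ in a Riemannian manifold $M^n$. If the sectional curvature of $M$ is at most $K$, then so is the Gaussian curvature of $\Sigma$. When $\Sigma$ is a disc, Bol's inequality \cite{Bol41} therefore gives
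\begin{equation}
\label{eq:iso}
4\pi A\leq L^2+KA^2,
\end{equation}
with equality for geodesic discs in the model surface of curvature $K$. For other topological types, (\ref{eq:iso}) cannot be proved from the intrinsic curvature bound alone, but it is still expected to hold for minimal surfaces.

For $K\leq 0$ much is known. In Euclidean space, the disc case is due to Carleman \cite{Car21}, and the case of connected boundary to Reid \cite{Re59} and Hsiung \cite{Hs61}. Li--Schoen--Yau \cite{LSY84} and Choe \cite{Ch90} treated two boundary components. The restriction on the boundary was removed by Brendle \cite{Bre21} in codimension at most two, and very recently by Li--Wu--Zhou \cite{LWZ26} in every codimension. For one or two boundary components, (\ref{eq:iso}) was proved by Choe and Gulliver \cite{CG92a} in hyperbolic space, and by Choe \cite{Ch99} in Cartan--Hadamard manifolds.

The case $K>0$ has been more resistant. For minimal surfaces in a hemisphere, Choe and Gulliver \cite{CG92b} obtained the weaker inequality $2\pi A\leq L^2+A^2$, as well as a sharp inequality in which $A$ is replaced by a smaller, weighted area. Their work leaves the following question (see also the survey \cite{Ch05}), in which we normalise $K=1$.

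\begin{question}
\label{q:main}
Does $4\pi A\leq L^2+A^2$ hold for minimal surfaces in a hemisphere of $\mathbb{S}^n$? Does it hold when the ambient curvature is only bounded above by $1$?
\end{question}

We are not aware of a published answer to either part, even for surfaces bounded by a single curve. Our main result answers both parts for such surfaces.

\begin{theorem}
\label{thm:main}
Let $M^n$ be a complete Riemannian manifold with sectional curvature at most $1$. Let $\Sigma\looparrowright M$ be a compact minimal surface with nonempty connected boundary, contained in a closed geodesic ball of radius $R$, where $2R<\min\{\pi,\inj(M)\}$. Then
\[4\pi A\leq L^2+A^2.\]
More precisely, if $L<2\pi$ then
\begin{equation}
\label{eq:main}
A\leq 2\pi-\sqrt{4\pi^2-L^2},
\end{equation}
and equality holds in (\ref{eq:main}) if and only if $\Sigma$ is embedded, totally geodesic, and isometric to a geodesic disc in $\mathbb{S}^2$.
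\end{theorem}

In the round sphere the statement reads as follows.

\begin{corollary}
\label{cor:hemisphere}
Every compact minimal surface with connected boundary in an open hemisphere of $\mathbb{S}^n$ satisfies $4\pi A\leq L^2+A^2$.
\end{corollary}

The bound on $R$ is optimal for (\ref{eq:main}), as a cap in $\mathbb{S}^2$ slightly larger than a hemisphere shows. We do use the connectedness of $\pr\Sigma$ in an essential way, and we do not settle Question \ref{q:main} for disconnected boundaries (see Remark \ref{rmk:connected}).

Theorem \ref{thm:main} will be deduced from an inequality of Bonnesen type (cf. \cite{Os79}), which also controls the extrinsic size of the surface.

\begin{theorem}
\label{thm:bonnesen}
Let $\Sigma$ be as in Theorem \ref{thm:main}, with $L<2\pi$. Then $\Sigma$ is contained in a closed geodesic ball, centred at a point of $\Sigma$, whose radius $\rho<\pit$ satisfies
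\begin{equation}
\label{eq:bonnesen}
L\sin\rho+(2\pi-A)\cos\rho\geq 2\pi.
\end{equation}
\end{theorem}

By scaling we also obtain a refinement of Choe's theorem for connected boundaries; see Corollary \ref{cor:hadamard}.

\subsection{Cone comparison}

The arguments of \cite{Ch90,CG92a,Ch99} compare $\Sigma$ with the cone over $\pr\Sigma$ whose vertex is a point $q\in\Sigma$. They rest on two facts. The cone angle is at least $2\pi$, so that the cone satisfies (\ref{eq:iso}); and the area of $\Sigma$ is at most that of the cone. As observed in \cite{CG92b}, the second fact is no longer available when $K>0$.

We keep the cone, but we allow $\Sigma$ to have more area than it does. Let $r$ be the distance from $q$ and $\d\theta$ the element of angle at the vertex, so that the cone has area $\int(1-\cos r)\d\theta$. We show that the \textit{innermost} $2\pi$ of the angle can still be counted with the weight $1-\cos r$, provided that the remaining angle is counted with the larger weight $\frac{\sin^2 r}{2\cos r}$. The proof uses a radial vector field with a pole at $q$, in the manner of the monotonicity formula and of \cite{Bre12}.

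\subsection{Balancing}

It then has to be shown that the excess angle costs enough boundary length to pay for its larger weight. We do not claim this for every vertex. We prove it when the points of $\pr\Sigma$ farthest from $q$ are \textit{balanced}, in the sense that no arc between consecutive farthest points carries more than half of the innermost angle. Each such arc can be developed into half of a spherical cap, where it is controlled by the classical calibration by circular arcs.

Finally, a balanced vertex is found by a topological argument, in the spirit of the centre of mass arguments of Hersch \cite{He70} and Li--Yau \cite{LY82}. Here the parameter space is the surface itself: if no point of $\Sigma$ were balanced, then $\Sigma$ would retract onto its boundary, up to homotopy.

\subsection{Overview of the paper}

Section \ref{sec:prelim} collects what we need about distance functions and the angle measure. The area estimate is proved in Section \ref{sec:area}, and the length estimate in Section \ref{sec:length}. In Section \ref{sec:balance} we find a balanced vertex, and in Section \ref{sec:proofs} we prove the main theorems.

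\section{Preliminaries}
\label{sec:prelim}

\subsection{Notation}

Throughout, $X:\Sigma\to M$ is a minimal immersion, smooth up to the boundary, which satisfies the hypotheses of Theorem \ref{thm:main}. Its image lies in the closed ball $B$ of radius $R$ about $o\in M$. We write $d$ and $\bar\nabla$ for the distance and connection of $M$, and $\nabla,\Lap$ for the gradient and Laplacian of $\Sigma$. The outer unit conormal is $\eta$. We identify $\pr\Sigma$ with $\mathbb{R}/L\mathbb{Z}$ by arclength $s$, and we write $\gamma=X|_{\pr\Sigma}$. The length of an arc $G\subset\pr\Sigma$ is $|G|$.

For $q\in\Sigma$ we set
\[r_q=d(X(q),X(\cdot)),\qquad \rho(q)=\max_{\pr\Sigma}r_q>0,\qquad \Phi(q)=\{s\in\pr\Sigma \mid r_q(s)=\rho(q)\}.\]
The components of $\pr\Sigma\setminus\Phi(q)$ are open arcs, which we call the \textit{gaps} of $q$. (A gap may be the complement of a single point.) The set
\[\mathcal{U}=\{q\in\Sigma \mid \rho(q)<\tfrac{\pi}{2}\}\]
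is open in $\Sigma$, and may contain boundary points. When $q$ is fixed we drop it from the notation, and $r'$ denotes the derivative of $r$ along $\pr\Sigma$.

\subsection{Distance functions}

Any two points of $B$ are at distance less than $\min\{\pi,\inj(M)\}$. So for $z\in B$ the function $r=d(z,\cdot)$ is smooth on $B\setminus\{z\}$, and the Hessian comparison theorem gives
\begin{equation}
\label{eq:hess}
\bar\nabla^2 r\geq \cot r\,(g-dr\otimes dr).
\end{equation}
Hence $\cos r$ is smooth on $B$ and $\bar\nabla^2\cos r\leq-(\cos r)g$. As $\Sigma$ is minimal, the function $u_z=\cos d(z,X(\cdot))$ satisfies
\begin{equation}
\label{eq:super}
\Lap u_z\leq-2u_z \quad\text{on }\Sigma.
\end{equation}
Note that $u_o>0$. In particular $\Sigma$ has no closed components, and so it is connected.

\begin{lemma}
\label{lem:max}
Suppose that $u\in C^2(\Sigma)$ satisfies $\Lap u\leq-2u$ on $\Sigma$ and $u>0$ on $\pr\Sigma$. Then $u>\min_{\pr\Sigma}u$ in the interior of $\Sigma$.
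\end{lemma}
\begin{proof}
If $u$ is not positive, then for some $\tau\geq0$ the function $u+\tau u_o$ is nonnegative and vanishes at an interior point. It is then superharmonic by (\ref{eq:super}), so it vanishes identically, which is impossible on $\pr\Sigma$. Thus $u>0$ and $\Lap u<0$, so $u$ has no interior minimum.
\end{proof}

\begin{lemma}
\label{lem:far}
Let $q\in\Sigma$.
\begin{enumerate}[(a)]
\item If $q\in\mathcal{U}$, then $r_q<\rho(q)$ in the interior of $\Sigma$.
\item If $q\notin\mathcal{U}$ and $L<2\pi$, then $q$ has a gap of length greater than $L/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), apply Lemma \ref{lem:max} to $u_{X(q)}$.

For (b), set $\omega=2\pi/L>1$. If there is no such gap, then the origin lies in the convex hull of $\{e^{i\omega s}\mid s\in\Phi(q)\}$. So there is a finitely supported probability measure $\nu$ on $\Phi(q)$ with $\int e^{i\omega s}\d\nu(s)=0$. Consider $u=\int u_{\gamma(s)}\d\nu(s)$, which satisfies $\Lap u\leq-2u$. For $s,t\in\pr\Sigma$, let $|s-t|\leq L/2$ be their distance along $\pr\Sigma$. Then
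\[\cos d(\gamma(s),\gamma(t))\geq\cos|s-t|\geq\cos(\omega|s-t|),\]
and the second inequality is strict unless $s=t$. Since $\nu$ is not a point mass, it follows that $u(t)>\int\cos(\omega(s-t))\d\nu(s)=0$ for every $t\in\pr\Sigma$. Lemma \ref{lem:max} now gives $\cos\rho(q)=u(q)>0$, contrary to $q\notin\mathcal{U}$.
\end{proof}

\subsection{The angle measure}

\begin{definition}
For $q\in\mathcal{U}$, the \textit{angle measure} $\theta_q$ on $\pr\Sigma$ is
\begin{equation}
\label{eq:theta}
\theta_q=\frac{\sqrt{1-(r')^2}}{\sin r}\d s+\pi\sum_{s\in\pr\Sigma,\ r(s)=0}\delta_s,\qquad r=r_q.
\end{equation}
\end{definition}

The sum is finite because $\gamma$ is an immersion. The first term is the element of angle of the cone of curvature $1$ over $\gamma$, as used in \cite{Ch99,CG03}. The atoms are included for the sake of the next lemma.

\begin{lemma}
\label{lem:cts}
The measure $\theta_q$ is finite, and it depends weakly continuously on $q\in\mathcal{U}$.
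\end{lemma}
\begin{proof}
The density in (\ref{eq:theta}) is continuous in $(q,s)$ wherever $r_q(s)>0$. So we only have to examine a neighbourhood of a pair $(q_0,s_0)$ with $r_{q_0}(s_0)=0$.

Let $w(s)=\exp_{X(q)}^{-1}\gamma(s)$, which is smooth in $(q,s)$. By the Gauss lemma, the density equals
\[(1+O(|w|^2))\frac{|w\wedge w'|}{|w|^2}.\]
For $q$ near $q_0$, the function $|w|^2$ has a nondegenerate local minimum at a point $s_q$ near $s_0$. Put $b=|w(s_q)|$, $\lambda=|w'(s_q)|$ and $t=s-s_q$. Then $b\to0$, $\lambda\to1$ and $s_q\to s_0$ as $q\to q_0$. Since $w\perp w'$ at $s_q$, Taylor's theorem gives
\[|w|^2=b^2+\lambda^2t^2+O(bt^2+|t|^3),\qquad |w\wedge w'|=\lambda b+O(b|t|+t^2).\]
So for small $\delta$, and $b,|t|\leq2\delta$, the density is
\[(1+O(\delta))\frac{\lambda b}{b^2+\lambda^2t^2}+O(1),\]
with constants independent of $q$ and $\delta$. If $b=0$, the first term vanishes and $\theta_q$ has an atom of mass $\pi$ at $s_q$ instead. In either case, for fixed $\delta$ and all $q$ close enough to $q_0$, the measure $\theta_q$ gives mass $\pi+O(\delta)$ to $(s_0-\delta,s_0+\delta)$. Both claims follow.
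\end{proof}

\section{Area estimate via radial vector fields}
\label{sec:area}

In this section we fix $q\in\mathcal{U}$. By Lemma \ref{lem:far}(a) we have $r\leq\rho<\pit$ on all of $\Sigma$. Let $N\geq1$ be the number of points of $\Sigma$ at which $r=0$.

\subsection{First variation}

\begin{lemma}
\label{lem:first-var}
Let $F:[0,\rho]\to[0,\infty)$ be continuous, piecewise smooth and nondecreasing. Then
\begin{equation}
\label{eq:first-var}
\int_\Sigma\left(\frac{F'(r)}{\sin r}|\nabla r|^2+\frac{2F(r)\cos r}{\sin^2r}(1-|\nabla r|^2)\right)+2\pi NF(0)\leq\int_{\pr\Sigma}F(r)\d\theta.
\end{equation}
\end{lemma}
\begin{proof}
Let $W=f(r)\bar\nabla r$, where $f=F/\sin r$. By (\ref{eq:hess}), almost everywhere on $\Sigma$ we have
\[\div_\Sigma W\geq f'|\nabla r|^2+f\cot r\,(2-|\nabla r|^2),\]
and the right hand side is the (nonnegative) first integrand of (\ref{eq:first-var}). On $\pr\Sigma$ we have $\pr_\eta r\leq\sqrt{1-(r')^2}$, because $|\bar\nabla r|=1$.

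Write $N=N_0+N_1$, where $N_0$ counts the interior zeros of $r$ and $N_1$ the boundary zeros. As $\delta\to0$, the flux of $W$ through $\{r=\delta\}$ tends to $(2\pi N_0+\pi N_1)F(0)$. Since $\Sigma$ is minimal, the divergence theorem on $\{r\geq\delta\}$ gives, in the limit,
\[\int_\Sigma\div_\Sigma W+(2\pi N_0+\pi N_1)F(0)\leq\int_{\pr\Sigma\cap\{r>0\}}F(r)\d\theta.\]
Now add $\pi N_1F(0)$, the contribution of the atoms of $\theta$, to both sides.
\end{proof}

Taking $F\equiv1$ gives the familiar lower bound for the cone angle:
\begin{equation}
\label{eq:2pi}
\theta_q(\pr\Sigma)\geq2\pi.
\end{equation}

\subsection{The innermost angle}

\begin{definition}
\label{def:core}
A \textit{core} of $q\in\mathcal{U}$ is a measure $m$ on $\pr\Sigma$ with $0\leq m\leq\theta_q$ and total mass $2\pi$, such that for some \textit{threshold} $t\in[0,\rho(q)]$,
\[\spt m\subset\{r_q\leq t\},\qquad\spt(\theta_q-m)\subset\{r_q\geq t\}.\]
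\end{definition}

\begin{lemma}
\label{lem:core}
The cores of $q\in\mathcal{U}$ form a nonempty convex set. If $q_k\to q$ in $\mathcal{U}$ and $m_k$ is a core of $q_k$, then a subsequence of $m_k$ converges weakly to a core of $q$.
\end{lemma}
\begin{proof}
By (\ref{eq:2pi}) there is a least $t_0$ with $\theta(\{r\leq t_0\})\geq2\pi$. Restricting $\theta$ to $\{r<t_0\}$, and adding a suitable multiple of its restriction to $\{r=t_0\}$, gives a core. Any threshold $t$ satisfies $t\geq t_0$. If $t>t_0$, then the core agrees with $\theta$ on $\{r\leq t_0\}$, and this set already carries all of its mass. So $t_0$ is a threshold for every core, which implies convexity.

For the last statement, pass to a subsequence along which $m_k$ and the thresholds converge. Each condition of Definition \ref{def:core} passes to the limit, by Lemma \ref{lem:cts} and the uniform convergence of $r_{q_k}$.
\end{proof}

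The following estimate is our substitute for the comparison of $\Sigma$ with its cone.

\begin{proposition}
\label{prop:area}
If $m$ is a core of $q\in\mathcal{U}$, then
\begin{equation}
\label{eq:area}
A\leq\int_{\pr\Sigma}(1-\cos r)\d m+\int_{\pr\Sigma}\frac{\sin^2r}{2\cos r}\d(\theta-m).
\end{equation}
\end{proposition}
\begin{proof}
The function
\[E(r)=\frac{\sin^2r}{2\cos r}-(1-\cos r)=\frac{(1-\cos r)^2}{2\cos r}\]
is strictly increasing on $[0,\pit)$, and $E(0)=0$. Let $t$ be a threshold for $m$, and set
\begin{equation}
\label{eq:F}
F(r)=1-\cos r+\max\{E(r),E(t)\}.
\end{equation}
Then $F'\geq\sin r$ and $F\geq\frac{\sin^2r}{2\cos r}$. So the first integrand in (\ref{eq:first-var}) is at least $1$, and
\begin{equation}
\label{eq:area-2}
A+2\pi NE(t)\leq\int_{\pr\Sigma}F(r)\d\theta.
\end{equation}
On $\spt m$ we have $F=1-\cos r+E(t)$, while on $\spt(\theta-m)$ we have $F=\frac{\sin^2r}{2\cos r}$. As $m$ has mass $2\pi$ and $N\geq1$, the result follows.
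\end{proof}

\section{Length estimate via calibration}
\label{sec:length}

\subsection{A calibration of the half-cap}

Fix $\rho\in(0,\pit)$. On the hemisphere $\{x_0>0\}\subset\mathbb{S}^2$ we use both polar coordinates $(r,\varphi)$ and Fermi coordinates $(\psi,\sigma)$, defined by
\[(x_0,x_1,x_2)=(\cos r,\ \sin r\cos\varphi,\ \sin r\sin\varphi)=(\cos\psi\cos\sigma,\ \sin\psi,\ \cos\psi\sin\sigma).\]
The metric is $d\psi^2+\cos^2\psi\,d\sigma^2$. On the half-cap $D=\{r\leq\rho,\ 0\leq\varphi\leq\pi\}$ we have $|\psi|\leq\rho$ and $\sigma\geq0$. Define a continuous $1$-form on $D$ by
\[\alpha=\cos\rho\,\sin\psi\,d\sigma-h(\psi)\,d\psi,\qquad h(\psi)=\sqrt{1-\frac{\cos^2\rho}{\cos^2\psi}}.\]
Its dual vector field $\alpha^\sharp$ is tangent to the circles of radius $\rho$ obtained by rotating $\{r=\rho\}$ about the $x_1$-axis.

\begin{lemma}
\label{lem:calibration}
The form $\alpha$ has the following properties.
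\begin{enumerate}[(a)]
\item $|\alpha|=\sin\rho$ on $D$.
\item $\alpha(\pr_\varphi)\geq\cos\rho\,\frac{\sin^2r}{\cos r}$ on $D$, with equality on $\{r=\rho\}$.
\item If $c$ is a Lipschitz path in $D$ from $(r,\varphi)=(\rho,0)$ to $(\rho,\varphi_1)$, then
\[\int_c\alpha=(1-\cos\rho)\varphi_1+\cos\rho\int_c(1-\cos r)\,d\varphi.\]
\item No such path that meets $\{r<\rho\}$ has velocity $\alpha^\sharp/\sin\rho$ almost everywhere.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), we compute $|\alpha|^2=\cos^2\rho\tan^2\psi+h^2=\sin^2\rho$.

For (b), note that $d\psi(\pr_\varphi)=-\sin\sigma$ and $d\sigma(\pr_\varphi)=\cos\sigma\tan\psi$. Since $r\leq\rho$ and $\cos r=\cos\psi\cos\sigma$, we also have
\[h=\cos\rho\sqrt{\sec^2\rho-\sec^2\psi}\geq\cos\rho\sqrt{\sec^2r-\sec^2\psi}=\cos\rho\,\frac{\tan\sigma}{\cos\psi},\]
with equality when $r=\rho$. Therefore
\[\alpha(\pr_\varphi)=\cos\rho\,\frac{\sin^2\psi\cos\sigma}{\cos\psi}+h\sin\sigma\geq\cos\rho\,\frac{\sin^2\psi\cos^2\sigma+\sin^2\sigma}{\cos\psi\cos\sigma}=\cos\rho\,\frac{\sin^2r}{\cos r}.\]

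For (c), both $\sin\psi\,d\sigma$ and $(1-\cos r)\,d\varphi$ are smooth primitives of the area form on the hemisphere, and $h\,d\psi$ has a $C^1$ primitive. So $\alpha-\cos\rho\,(1-\cos r)\,d\varphi$ is exact, and we may integrate it along $\{r=\rho\}$ instead of along $c$. By (b), its value there on $\pr_\varphi$ is $\sin^2\rho-\cos\rho\,(1-\cos\rho)=1-\cos\rho$.

For (d), consider $\tau=\arccos(\cos\rho/\cos\psi)-\sigma$. This function is continuous on $D$, vanishes on $\{r=\rho\}$, and is smooth and positive on $\{r<\rho\}$. On the latter set,
\[d\tau=-\frac{\cos\rho\,\sin\psi}{h\cos^2\psi}\,d\psi-d\sigma,\qquad\alpha^\sharp=-h\,\pr_\psi+\frac{\cos\rho\,\sin\psi}{\cos^2\psi}\,\pr_\sigma,\]
so $d\tau(\alpha^\sharp)=0$. Along a path with the stated velocity, $\tau$ would be locally constant wherever it is positive. But it vanishes at the endpoints, so it would vanish identically.
\end{proof}

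\subsection{Developing the gaps}

\begin{lemma}
\label{lem:gap}
Let $G$ be a gap of $q\in\mathcal{U}$, and let $m$ be a measure with $0\leq m\leq\theta$.
\begin{enumerate}[(a)]
\item If $m(G)\leq\pi$, then
\begin{equation}
\label{eq:gap}
|G|\sin\rho\geq\int_G(1-\cos\rho\cos r)\d m+\cos\rho\int_G\frac{\sin^2r}{\cos r}\d(\theta-m).
\end{equation}
The inequality is strict if $m=\theta$ on $G\cap\{r>0\}$.
\item If $m(G)\geq\pi$, then $|G|\geq2\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $G=(s_0,s_1)$, and suppose first that $m(G)\leq\pi$. Let $c(s)\in D$ be the point with polar coordinates
\[r=r(s),\qquad\varphi=m((s_0,s]).\]
The angle $\varphi$ can only jump at the finitely many zeros of $r$, so $c$ is continuous. Away from those zeros, write $\d m=a\d s$ and $\d(\theta-m)=b\d s$, where $a,b\geq0$. Then $\dot c=r'\pr_r+a\,\pr_\varphi$ almost everywhere, and by (\ref{eq:theta}) the vector
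\[\xi=\dot c+b\,\pr_\varphi=r'\pr_r+(a+b)\pr_\varphi\]
has unit length. In particular $c$ is a $1$-Lipschitz path from $(\rho,0)$ to $(\rho,m(G))$.

By Lemma \ref{lem:calibration}(a) and (b),
\[\sin\rho\geq\alpha(\xi)\geq\alpha(\dot c)+b\cos\rho\,\frac{\sin^2r}{\cos r}.\]
By Lemma \ref{lem:calibration}(c),
\[\int_c\alpha=(1-\cos\rho)\,m(G)+\cos\rho\int_G(1-\cos r)\d m=\int_G(1-\cos\rho\cos r)\d m.\]
Integrating over $G$ therefore gives (\ref{eq:gap}); note that the atoms do not contribute to its last term. If $b=0$ and equality holds, then $\dot c=\alpha^\sharp/\sin\rho$ almost everywhere. As $r<\rho$ on $G$, this contradicts Lemma \ref{lem:calibration}(d).

For (b), we may scale $m$ down so that $m(G)=\pi$. Then $c$ is a $1$-Lipschitz path joining $(\rho,0)$ to $(\rho,\pi)$, and these points are at distance $2\rho$.
\end{proof}

\begin{definition}
A core $m$ of $q\in\mathcal{U}$ is \textit{balanced} if $m(G)\leq\pi$ for every gap $G$ of $q$.
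\end{definition}

\begin{proposition}
\label{prop:balanced}
If $m$ is a balanced core of $q\in\mathcal{U}$, then
\begin{equation}
\label{eq:balanced}
L\sin\rho+(2\pi-A)\cos\rho\geq2\pi+\cos\rho\int_{\pr\Sigma}\frac{\sin^2r}{2\cos r}\d(\theta-m).
\end{equation}
\end{proposition}
\begin{proof}
On the set $\Phi(q)$ we have $r=\rho$ and $r'=0$, so $\sin\rho\d\theta=\d s$ there. Hence (\ref{eq:gap}) holds, with equality, if $G$ is replaced by $\Phi(q)$. Adding the inequalities (\ref{eq:gap}) for all the gaps, and using that $m$ has mass $2\pi$, we find
\[L\sin\rho\geq2\pi(1-\cos\rho)+\cos\rho\left(\int_{\pr\Sigma}(1-\cos r)\d m+\int_{\pr\Sigma}\frac{\sin^2r}{\cos r}\d(\theta-m)\right).\]
The result now follows from Proposition \ref{prop:area}.
\end{proof}

\section{Existence of a balanced vertex}
\label{sec:balance}

\begin{proposition}
\label{prop:exist}
If $L<2\pi$, then some point of $\mathcal{U}$ has a balanced core.
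\end{proposition}
\begin{proof}
Suppose not. We will single out a gap $G(q)$ of every $q\in\Sigma$, and use these gaps to map $\Sigma$ to its boundary.

\textit{Step 1: Definition of $G(q)$.} If $q\notin\mathcal{U}$, let $G(q)$ be the unique gap of length greater than $L/2$, which exists by Lemma \ref{lem:far}(b).

If $q\in\mathcal{U}$, then every core of $q$ gives mass greater than $\pi$ to exactly one gap. This gap does not depend on the core. Indeed, if $m(G)>\pi$ and $m'(G')>\pi$ for distinct gaps $G,G'$, then some convex combination of $m$ and $m'$ gives mass exactly $\pi$ to $G$. By Lemma \ref{lem:core} this combination is a core, and it is clearly balanced. We let $G(q)$ be the gap in question.

\textit{Step 2: If $I\subset G(q)$ is a compact arc, then $I\subset G(q')$ for all $q'$ near $q$.} It suffices to take a sequence $q_k\to q$ and to show that $I\subset G(q_k)$ along a subsequence. We are free to enlarge $I$ within $G(q)$. Since $\max_I r_q<\rho(q)$, for large $k$ the arc $I$ lies in some gap $G_k$ of $q_k$, and we must show that $G_k=G(q_k)$.

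Suppose first that $q\in\mathcal{U}$. By Lemma \ref{lem:core} we may assume that cores $m_k$ of $q_k$ converge weakly to a core $m$ of $q$. As $m(G(q))>\pi$, we can enlarge $I$ so that its interior has $m$-mass greater than $\pi$. Then $m_k(G_k)\geq m_k(I)>\pi$ for large $k$, and so $G_k=G(q_k)$.

Now suppose that $q\notin\mathcal{U}$, and enlarge $I$ so that $|I|>L/2$. For large $k$ we also have $|G(q_k)|>L/2$. If $q_k\notin\mathcal{U}$ this holds by definition. If $q_k\in\mathcal{U}$ it follows from Lemma \ref{lem:gap}(b), since $2\rho(q_k)\to2\rho(q)\geq\pi>L/2$. So $G(q_k)$ meets $I$, and again $G_k=G(q_k)$.

\textit{Step 3: If $q\in\pr\Sigma$, then $q\in G(q)$.} As $r_q(q)=0$, the point $q$ lies in one of its own gaps, say $G$. If $q\notin\mathcal{U}$, then $|G|\geq2\rho(q)\geq\pi>L/2$, so $G=G(q)$.

If $q\in\mathcal{U}$, we claim that it has a core $m$ with $m(\{q\})=\pi$. If $r_q$ has no other zero on $\pr\Sigma$, then every threshold is positive, and so every core will do. If it has another zero $s$, we may take $m=\pi\delta_q+\pi\delta_s$. For such a core, every gap other than $G$ has mass at most $\pi$. So $G=G(q)$ in this case too.

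\textit{Step 4: Conclusion.} By Step 2 and compactness, there are finitely many open sets $U_j$ covering $\Sigma$, and points $s_j\in\pr\Sigma$, such that $s_j\in G(q)$ for all $q\in U_j$. Choose a partition of unity $\chi_j$ with $\spt\chi_j\subset U_j$. Arclength identifies each $G(q)$ with an interval, so convex combinations of its points are well defined. We may thus set
\[f(q)=\sum_j\chi_j(q)\,s_j\in G(q).\]
The map $f:\Sigma\to\pr\Sigma$ is continuous. Indeed, given $q$, choose a compact arc $I\subset G(q)$ containing every $s_j$ with $q\in\spt\chi_j$. For $q'$ near $q$, only these indices contribute to $f(q')$, and $I\subset G(q')$ by Step 2. So the convex combination may be computed in the fixed arc $I$.

For $q\in\pr\Sigma$, both $q$ and $f(q)$ lie in $G(q)$ by Step 3. Interpolating linearly between them in $G(q)$ gives a homotopy from $f|_{\pr\Sigma}$ to the identity; it is continuous for the same reason as $f$. So $f|_{\pr\Sigma}$ has degree $1$ modulo $2$. This is impossible, because $f$ is defined on all of $\Sigma$, and the class of $\pr\Sigma$ vanishes in $H_1(\Sigma;\mathbb{Z}_2)$.
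\end{proof}

\begin{remark}
\label{rmk:connected}
The results of Section \ref{sec:area} hold for any number of boundary components. Connectedness is used in Lemma \ref{lem:far}(b), in Proposition \ref{prop:exist}, and to know that $\pr\Sigma\setminus\Phi(q)$ consists of arcs which end on $\Phi(q)$. A boundary component that does not meet $\Phi(q)$ cannot be developed as in Lemma \ref{lem:gap}.
\end{remark}

\section{Proofs of the main theorems}
\label{sec:proofs}

\subsection{The inequalities}

\begin{proof}[Proof of Theorem \ref{thm:bonnesen}]
By Proposition \ref{prop:exist}, some $q\in\mathcal{U}$ has a balanced core. By Lemma \ref{lem:far}(a), the image of $\Sigma$ lies in the closed ball of radius $\rho=\rho(q)<\pit$ about $X(q)$. Proposition \ref{prop:balanced} then gives (\ref{eq:bonnesen}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, the inequalities]
If $L\geq2\pi$, then $4\pi A-A^2\leq4\pi^2\leq L^2$ and there is nothing to prove. If $L<2\pi$, then (\ref{eq:bonnesen}) forces $A<2\pi$, and by the Cauchy--Schwarz inequality
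\begin{equation}
\label{eq:CS}
2\pi\leq L\sin\rho+(2\pi-A)\cos\rho\leq\sqrt{L^2+(2\pi-A)^2}.
\end{equation}
This gives both $4\pi A\leq L^2+A^2$ and (\ref{eq:main}).
\end{proof}

\subsection{Rigidity}

\begin{proof}[Proof of Theorem \ref{thm:main}, the equality case]
A geodesic disc of radius $\rho<\pit$ in $\mathbb{S}^2$ has $L=2\pi\sin\rho$ and $A=2\pi(1-\cos\rho)$, so it gives equality in (\ref{eq:main}).

Conversely, suppose that equality holds in (\ref{eq:main}), and let $m$ be a balanced core of $q\in\mathcal{U}$. Then equality holds throughout (\ref{eq:CS}), so (\ref{eq:balanced}) shows that $m=\theta$ on $\{r>0\}$. Moreover, equality must hold in (\ref{eq:area}), and in (\ref{eq:gap}) for every gap. By the strict inequality in Lemma \ref{lem:gap}(a), there are no gaps. That is, $r\equiv\rho$ on $\pr\Sigma$. In particular $q$ is an interior point, and the threshold of $m$ is $t=\rho$.

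The function in (\ref{eq:F}) is now $F=1-\cos r+E(\rho)$, where $E(\rho)>0$. Equality in (\ref{eq:area}) requires $N=1$ and equality in (\ref{eq:area-2}), so that $\div_\Sigma W=1$ in the proof of Lemma \ref{lem:first-var}. In the interior of $\Sigma$ we have $r<\rho$, and hence $2F\cos r>\sin^2r$. It follows that
\[|\nabla r|=1,\qquad\Lap r=\cot r\qquad\text{on }\Sigma\setminus\{q\}.\]
Thus $\bar\nabla r$ is tangent to $\Sigma$, and the integral curves of $\nabla r$ are mapped by $X$ to radial geodesics of $M$. Each of them runs from $q$, the only zero of $r$, to $\pr\Sigma$. So $X$ embeds $\Sigma$ as the image under $\exp_{X(q)}$ of the disc of radius $\rho$ in $dX(T_q\Sigma)$. In polar coordinates the induced metric is $dr^2+J^2d\varphi^2$, where $\pr_r\log J=\Lap r=\cot r$. Hence $J=\sin r$, and $\Sigma$ is isometric to a geodesic disc in $\mathbb{S}^2$. Finally, $\Sigma$ is minimal and has curvature $1$, while the curvature of $M$ is at most $1$. By the Gauss equation, the second fundamental form vanishes.
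\end{proof}

Corollary \ref{cor:hemisphere} follows at once, since $\inj(\mathbb{S}^n)=\pi$ and a compact subset of an open hemisphere lies in a ball of radius less than $\pit$.

\subsection{The limit of nonpositive curvature}

\begin{corollary}
\label{cor:hadamard}
Let $\Sigma$ be a compact minimal surface with connected boundary in a Cartan--Hadamard manifold. Then $\Sigma$ is contained in a closed geodesic ball, centred at a point of $\Sigma$, whose radius $\rho$ satisfies
\[L^2-4\pi A\geq(L-2\pi\rho)^2.\]
\end{corollary}
\begin{proof}
For all small $k>0$, Theorem \ref{thm:bonnesen} applies in the metric $k^2g$. Its proof gives points $q_k\in\Sigma$ for which, measured in $g$, the surface lies within distance $\rho_k=\rho(q_k)$ of $X(q_k)$, and
\[kL\sin(k\rho_k)+(2\pi-k^2A)\cos(k\rho_k)\geq2\pi.\]
Along a sequence $k\to0$ we may assume that $q_k\to q$, so that $\rho_k\to\rho=\rho(q)$. Subtracting $2\pi$ and dividing by $k^2$ gives $\rho L-A-\pi\rho^2\geq0$ in the limit, which is equivalent to the claim.
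\end{proof}

\end{document}
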